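\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\grad}{\nabla}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\D}{\mathcal D}
\newcommand{\Os}{\mathcal O}
\DeclareMathOperator{\dv}{div}

\title{On the regularity of the solution to the compressible Euler equations with critical fractional diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the full compressible Euler system with diffusion of order one, in any dimension, we show that an entropy solution is smooth as long as its density and temperature stay bounded above and below. No smallness, symmetry or bound on the velocity is assumed. In particular, critical diffusion prevents shocks, and a smooth periodic flow of an ideal gas can break down only through infinite temperature or vacuum. An explicit example shows that the corresponding statement is false for general symmetric hyperbolic systems.
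\end{abstract}

\section{Introduction}

We study the equations of gas dynamics with fractional diffusion
\begin{equation}\label{e:euler}
\begin{aligned}
\rho_t+\dv(\rho v)+\Lambda\rho&=0,\\
(\rho v)_t+\dv(\rho v\otimes v)+\grad p+\Lambda(\rho v)&=0,\\
E_t+\dv((E+p)v)+\Lambda E&=0,
\end{aligned}
\end{equation}
in $\R^n$, $n\geq1$. Here $\Lambda=(-\Delta)^{1/2}$, $E=e+\rho|v|^2/2$, and $e$ is the internal energy per unit volume. The pressure $p(\rho,e)$ comes from any thermodynamically stable equation of state. The main example is the ideal gas, for which $p=\rho\theta$ and $e=c_v\rho\theta$, where $\theta$ is the temperature. With $U=(\rho,\rho v,E)$, the system is the case $a=1$ of
\begin{equation}\label{e:system}
U_t+\dv F(U)+\Lambda^aU=0.
\end{equation}

When $a>1$, the diffusion dominates at small scales, and a solution with values in a compact set of states is smooth by Duhamel's formula, as in \cite{DGV}. When $a<1$, shocks form already for the Burgers equation \cite{ADV,KNS}. When $a=1$, the equation and the $L^\infty$ norm are both invariant under the scaling $U(\ell x,\ell t)$, so that zooming in gives no advantage.

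For scalar equations the critical case is well understood. Regularity was proved for the quasi-geostrophic equation by Kiselev, Nazarov and Volberg \cite{KNV} and by Caffarelli and Vasseur \cite{CV}, and for the Burgers equation in \cite{KNS,CC}. Silvestre \cite{S} obtained a H\"older estimate for an arbitrary bounded drift. It settles the critical Hamilton-Jacobi equation, and also every scalar conservation law (see \cite{AB}). These proofs use maximum principles or truncations of a scalar unknown. The same is true for the one dimensional Euler alignment system \cite{DKRT}, which has no pressure. For systems with sound waves and diffusion of order one, the regularity results we know concern short times or small data; see for instance \cite{An,LLY} and their references.

In this article we prove a regularity theorem for large solutions of \eqref{e:euler}. Our hypothesis is that
\begin{equation}\label{e:bounds}
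M^{-1}\leq\rho\leq M,\qquad M^{-1}\leq e\leq M
\end{equation}
for some $M$, however large. For an ideal gas this says that the density and the temperature are bounded above and below. The main result (Theorem \ref{t:main}) is that every entropy solution in $\R^n\times(0,T)$ which satisfies \eqref{e:bounds} is classical, and
\begin{equation}\label{e:main}
|\grad^j(\rho,v,e)(x,t)|\leq\frac{C_j}{t^j}\qquad\text{for all }j\geq1.
\end{equation}
The constants depend only on $j$, $n$, $M$ and the equation of state. They do not depend on the initial data or on any norm of the velocity. Thus there are no shocks, contact discontinuities or vortex sheets, and vortex stretching cannot produce a singularity while \eqref{e:bounds} holds. For a smooth periodic flow of an ideal gas it follows (Theorem \ref{t:cauchy}) that blow up requires $\sup\theta=\infty$ or $\inf\rho=0$.

A conditional theorem of this kind was proposed by Nash \cite{N} for viscous, heat conducting fluids. For the Navier-Stokes-Fourier system, such criteria were obtained by Sun, Wang and Zhang \cite{SWZ} and by Feireisl, Wen and Zhu \cite{FWZ}. There the diffusion has order two. Here it has order one, and below this order \eqref{e:main} fails (Proposition \ref{p:super}). We do not expect the theorem to hold with no hypothesis at all, since compressible flows can implode even with second order viscosity \cite{MRRS}. We also point out that the diffusion in \eqref{e:euler} acts on all the conserved quantities, as in the usual parabolic regularization \cite{T,GP}, and that we use the energy equation. The isentropic system, and models with no diffusion of mass, are not covered.

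The result is not a general fact about hyperbolic systems. In Theorem \ref{t:example} we give a symmetric $2\times2$ system with critical diffusion and an explicit bounded smooth solution that develops a jump.

Let us describe the proof. The entropy production of \eqref{e:euler} is comparable to
\begin{equation}\label{e:D}
\D(x,t)=\int_{\R^n}\frac{|Z(x,t)-Z(y,t)|^2}{|x-y|^{n+1}}\dd y,\qquad Z=(\rho,v,e).
\end{equation}
If $Z$ oscillates by a fixed amount in a ball of radius $r$, then $\D\geq c/r$ at \emph{every} point of that ball. Hence the specific entropy $s$ of the gas there should rise by a fixed amount in a time of order $r$. Since $s$ is bounded, this cannot happen at too many consecutive scales. Once the oscillation is small at one scale, a linearization shows that it decays at all smaller ones. So a single scalar quantity controls the whole system.

Turning information in measure into a pointwise gain through the tail of the kernel is the idea of the point estimate in \cite{S}; pointwise lower bounds for quantities like \eqref{e:D} are also central in \cite{CoV}. The estimate of \cite{S} needs a bounded drift, whereas our drift $v$ is controlled only by the energy, which is supercritical. We show that the entropy production also bounds the drift, relative to a frame that moves with the mean flow. We then replace the comparison argument of \cite{S} by an integral one, in which the entropies $\rho e^{-ks}$, with $k$ large, are tested against a shrinking Poisson kernel. These entropies belong to the family of Harten \cite{H}, used by Tadmor \cite{T} for the minimum entropy principle. Following a mollified flow is an idea we take from Vasseur \cite{V}.

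Section \ref{s:prelim} contains the definitions. The velocity is controlled in section \ref{s:mean}. The central step is Lemma \ref{l:small}, in section \ref{s:small}. Section \ref{s:improve} contains the linearization, and the main theorem is proved in section \ref{s:reg}. In section \ref{s:cauchy} we apply it to the Cauchy problem, and in section \ref{s:examples} we give the two negative results. One technical lemma is left for the appendix.

\section{Preliminaries}\label{s:prelim}

The Poisson kernel and the operator $\Lambda$ are given by
\[
P_r(x)=\frac{c_n\,r}{(r^2+|x|^2)^{(n+1)/2}},\qquad
\Lambda f(x)=c_n\,\mathrm{p.v.}\!\int_{\R^n}\frac{f(x)-f(y)}{|x-y|^{n+1}}\dd y,
\]
with $\int P_r=1$. We will use that
\begin{gather}
-\Lambda P_r=\partial_rP_r=\frac{P_r}{r}\,\frac{|x|^2-nr^2}{|x|^2+r^2},\qquad
|\grad^jP_r|\leq\frac{C_jP_r}{(r+|x|)^j},\label{e:P1}\\
P_r(x)\leq\frac{c_nr}{|x|^{n+1}},\qquad P_r(x-z)\leq C_LP_r(x)\quad\text{if }|z|\leq Lr.\label{e:P2}
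\end{gather}

An \emph{equation of state} is a smooth function $S(\rho,e)$ on $(0,\infty)^2$, the entropy per unit volume, such that $S_e>0$ and $D^2S$ is negative definite. The temperature, pressure and specific entropy are
\[
\theta=1/S_e,\qquad p=\theta(S-\rho S_\rho)-e,\qquad s=S/\rho.
\]
The ideal gas corresponds to $s=c_v\log(e/\rho)-\log\rho$, with $c_v>0$. A constant is called \emph{universal} if it depends only on $n$, $S$ and the number $M$ in \eqref{e:bounds}. The letters $C$ and $c$ denote positive universal constants. A coefficient $\nu>0$ in front of $\Lambda$ can be removed by using $\nu t$, $v/\nu$ and $e/\nu^2$ as new variables, so our results hold for any $\nu>0$.

The function $-S$ is a strictly convex function of $U$. The difference between its value at $U'$ and its tangent plane at $U$ is the relative entropy
\[
\eta(Z'|Z)=S+S_\rho(\rho'-\rho)+S_e(e'-e)-S(\rho',e')+\frac{\rho'|v'-v|^2}{2\theta},
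\]
where $S$, $S_\rho$, $S_e$ and $\theta$ are evaluated at $(\rho,e)$. For states that satisfy \eqref{e:bounds}, with arbitrary velocities,
\begin{equation}\label{e:equiv}
c|Z'-Z|^2\leq\eta(Z'|Z)\leq C|Z'-Z|^2.
\end{equation}
If we multiply \eqref{e:euler} by the gradient of $S$ with respect to $U$, we find that smooth solutions satisfy, with equality,
\begin{equation}\label{e:entropy}
S_t+\dv(Sv)+\Lambda S\geq\sigma:=c_n\int_{\R^n}\frac{\eta(Z(y,t)|Z(x,t))}{|x-y|^{n+1}}\dd y.
\end{equation}
By \eqref{e:equiv}, $c\D\leq\sigma\leq C\D$.

\begin{definition}\label{d:sol}
Let $I$ be an open interval, and let $Z=(\rho,v,e)$ be a measurable function in $\R^n\times I$ which satisfies \eqref{e:bounds}. We call it an \emph{entropy solution} if $\D\in L^1_{loc}$,
\[
v\in L^\infty_{loc}\big(I;L^2(P_1\dd x)\big)\cap L^3_{loc}\big(I;L^3(P_1\dd x)\big),
\]
and \eqref{e:euler} and \eqref{e:entropy} hold in the sense of distributions.
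\end{definition}

The conditions on $v$ serve only to give a meaning to the energy and its flux. These norms never enter the estimates. Smooth periodic solutions which satisfy \eqref{e:bounds} are entropy solutions. \emph{Until the end of section \ref{s:reg}, $Z$ denotes an entropy solution in $\R^n\times I$.}

The definition and the constant $M$ are invariant under translations, under the scaling $Z(\ell x,\ell t)$, and under the Galilean transformations $Z(x+tb,t)-(0,b,0)$, $b\in\R^n$.

We choose $\rho$ and $\rho v$ weakly continuous in time, as the equations allow. A \emph{good time} is a Lebesgue point of $t\mapsto Z(\cdot,t)\in L^2(P_1\dd x)$. Almost every time is good, and this notion is preserved by the invariances above.

If $|\psi|+|\psi_t|+|\grad\psi|+|\grad^2\psi|$ is bounded by a multiple of $P_1$, then so is $|\Lambda\psi|$. By truncation, such functions can be used as test functions in \eqref{e:euler}, and in \eqref{e:entropy} when $\psi\geq0$. In particular $\int\D P_1\dd x$ is locally integrable in time. The resulting relations hold in the sense of distributions in $t$, and in integrated form between any two good times.

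The single inequality \eqref{e:entropy} implies a family of them. For smooth solutions this is the chain rule and convexity. The general case is proved in the appendix.

\begin{lemma}[Exponential entropies]\label{l:exp}
For every $k>0$, the function $g=\rho e^{-ks}$ satisfies
\[
g_t+\dv(gv)+\Lambda g\leq-ke^{-ks}\sigma\leq-ck\,g\,\D
\]
in the sense of distributions, where $c$ does not depend on $k$.
\end{lemma}

We measure the oscillation of $Z$ at scale $r$ around a point $z$ by
\[
\Os_r(z,t)=\min_{\bar Z\in\R^{n+2}}\int|Z(x,t)-\bar Z|^2P_r(x-z)\dd x.
\]
The minimum is attained at $\bar Z=(P_r*Z)(z,t)$. From \eqref{e:P2} we get two pointwise lower bounds for the dissipation:
\begin{gather}
\int|Z(x,t)-Z(y,t)|^2P_r(x-y)\dd y\leq c_nr\,\D(x,t),\label{e:point}\\
\Os_r(z,t)\leq C_L\,r\,\D(x,t)\qquad\text{if }|x-z|\leq Lr.\label{e:point2}
\end{gather}

\section{Mean velocities}\label{s:mean}

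The mean velocity of the gas at scale $r$ is
\[
V_r(z,t)=\frac{P_r*(\rho v)}{P_r*\rho}(z,t).
\]
It is continuous in $(r,z,t)$ and smooth in $(r,z)$. It is an average of $v$ with respect to a probability density bounded by $M^2P_r(\cdot-z)$. Therefore
\begin{equation}\label{e:poincare}
\int|v-V_r(z,t)|^2P_r(x-z)\dd x\leq C\,\Os_r(z,t)\leq Cr\int\D\,P_r(x-z)\dd x
\end{equation}
at good times. The second inequality is \eqref{e:point2} averaged over $B_r(z)$.

By Galilean invariance there is no universal bound for $V_r$. However, there is one for its derivatives.

\begin{lemma}\label{l:mean}
If $[t-r,t]\subset I$, then $|\grad V_r(z,t)|+|\partial_rV_r(z,t)|\leq C/r$ for all $z$.
\end{lemma}

\begin{proof}
Using the invariances, we assume that $r=1$, $(z,t)=(0,0)$ and $V_1(0,0)=0$. For $t\in[-1,0]$ let
\[
b(t)=\Big|\int\rho v\,P_1\dd x\Big|,\qquad d(t)=\int\D\,P_1\dd x.
\]
Then $b$ is continuous, $b(0)=0$, and by \eqref{e:poincare}
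\begin{equation}\label{e:v2}
\int|v|^2P_1\dd x\leq C(b^2+d).
\end{equation}
We test \eqref{e:entropy} with $P_1$. Since $S$ is bounded,
\[
\int_t^0d\leq C+C\int_t^0\!\!\int|v|P_1\leq C+C\int_t^0(b+\sqrt d).
\]
Absorbing the last term,
\begin{equation}\label{e:d}
\int_t^0d\leq C+C\int_t^0b^2.
\end{equation}
Now let $\phi$ be any of the functions $P_1$, $\partial_iP_1$ or $\partial_rP_r|_{r=1}$. The pressure is bounded, so the momentum equation and \eqref{e:v2} give
\begin{equation}\label{e:mom}
\Big|\frac{\mathrm d}{\mathrm dt}\int\rho v\,\phi\dd x\Big|+\Big|\int\rho v\,\phi\dd x\Big|\leq C\int(1+|v|^2)P_1\dd x\leq C(1+b^2+d).
\end{equation}
Taking $\phi=P_1$ and using \eqref{e:d}, we obtain $b(t)\leq C_1+C_1\int_t^0b^2$ for a universal $C_1\geq1$. Hence $b\leq2C_1$ in $[-\tau_0,0]$, with $\tau_0=1/(2C_1^2)$. By \eqref{e:d} and \eqref{e:mom}, each of the functions $\int\rho v\,\phi\dd x$ is then universally bounded in $W^{1,1}(-\tau_0,0)$, and in particular at $t=0$.

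Since $P_1*(\rho v)$ vanishes at $(0,0)$, the derivatives of $V$ there are, up to a sign, these quantities divided by $P_1*\rho\geq1/M$.
\end{proof}

The next corollary takes the place of a bound on the drift.

\begin{cor}\label{c:drift}
Let $t$ be a good time and $r,\ell>0$, with $[t-\max(r,\ell),t]\subset I$. Then, for all $x$ and $z$,
\[
|v(x,t)-V_r(z,t)|\leq C\left(\Big|\log\frac r\ell\Big|+\frac{|x-z|}{\max(r,\ell)}+\sqrt{\ell\,\D(x,t)}\right).
\]
\end{cor}

\begin{proof}
By Jensen's inequality and \eqref{e:point}, $|v(x,t)-V_\ell(x,t)|^2\leq C\ell\,\D(x,t)$. We compare $V_\ell(x,t)$ with $V_r(z,t)$ using Lemma \ref{l:mean}, moving the center at the larger of the two scales.
\end{proof}

\section{The small oscillation lemma}\label{s:small}

In this section and the next we work with negative times and write $\tau=-t$. A \emph{mean trajectory} is a solution of
\[
X'(t)=V_\tau(X(t),t).
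\]
The averaging scale thus shrinks as $t$ approaches zero. This notion is preserved by scaling and by Galilean transformations. Given a mean trajectory, we write
\[
\Os(t)=\Os_\tau(X(t),t).
\]
The following lemma is where large solutions are handled. It says that the oscillation must become small within a bounded number of scales.

\begin{lemma}[Small oscillation]\label{l:small}
There is a universal $R\geq1$ with the following property. For each $\eps\in(0,1)$ there is $\tau_\eps\in(0,1)$, depending only on $\eps$ and on universal constants, such that if $[-R-1,-\tau_\eps]\subset I$ and $X$ is a mean trajectory in $[-1,-\tau_\eps]$, then $\Os(t)\leq\eps$ for some good time $t\in[-1,-\tau_\eps]$.
\end{lemma}

\begin{proof}
Let $y=x-X(t)$ and $\psi(x,t)=P_{2\tau}(y)$. This kernel concentrates twice as fast as the solution of the backward equation $\psi_t=\Lambda\psi$, which produces a favorable sign away from its center. Indeed, by \eqref{e:P1},
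\begin{equation}\label{e:Lpsi}
\mathcal L\psi:=\psi_t+v\cdot\grad\psi-\Lambda\psi
=\frac\psi{2\tau}\,\frac{4n\tau^2-|y|^2}{4\tau^2+|y|^2}+(v-X')\cdot\grad\psi.
\end{equation}
The first term is at most $n\psi/(2\tau)$ everywhere. If $R^2\geq8n+4$, it is at most $-\psi/(4\tau)$ where $|y|\geq R\tau$.

For the second term we apply Corollary \ref{c:drift} with $z=X(t)$, $r=\tau$ and $\ell=R\tau$:
\begin{align*}
|v-X'||\grad\psi|&\leq\frac{C\psi}{\tau+|y|}\left(\log R+\frac{|y|}{R\tau}+\sqrt{R\tau\D}\right)\\
&\leq\psi\left(\D+\frac{C\log R}{\tau+|y|}+\frac C{R\tau}+\frac{CR\tau}{(\tau+|y|)^2}\right).
\end{align*}
Here $C$ does not depend on $R$. Where $|y|\geq R\tau$, the last three terms in the parentheses add up to at most $C(1+\log R)/(R\tau)$. We fix $R$ so large that this is less than $1/(8\tau)$. Then, in all of $\R^n$,
\begin{equation}\label{e:Lpsi2}
\mathcal L\psi\leq\psi\left(\D-\frac1{8\tau}+\frac C\tau\,\mathbf 1_{\{|y|<R\tau\}}\right).
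\end{equation}

Suppose that $\Os(t)>\eps$ at every good time in $[-1,-\tau_\eps]$. By \eqref{e:point2}, $1/\tau\leq C\D/\eps$ wherever $|y|<R\tau$. So \eqref{e:Lpsi2} becomes
\[
\mathcal L\psi\leq\psi\left(\frac{C_2}\eps\D-\frac1{8\tau}\right)
\]
for a universal $C_2$. We test the inequality of Lemma \ref{l:exp} with $\psi$, choosing $k$ so that $ck=C_2/\eps$. The terms containing $\D$ cancel:
\[
\frac{\mathrm d}{\mathrm dt}\int g\psi\dd x\leq\int g\,(\mathcal L\psi-ck\D\psi)\dd x\leq-\frac1{8\tau}\int g\psi\dd x.
\]
By \eqref{e:bounds}, $K^{-1}\leq\int g\psi\dd x\leq K$, where $K=Me^{Ck}$. Integrating in time,
\[
\frac1{8K}\log\frac1{\tau_\eps}\leq K.
\]
This is a contradiction if we choose $\tau_\eps=\exp(-9K^2)$.
\end{proof}

\section{Improvement of oscillation}\label{s:improve}

We now show that a small oscillation decays. The scheme is the usual one in partial regularity theory, with the relative entropy inequality of Dafermos and DiPerna \cite{Da,Di} as the energy estimate. The flux of the relative entropy is cubic in $v$, and we control it with Corollary \ref{c:drift}.

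\begin{lemma}[Energy estimate]\label{l:energy}
There is a universal $\eps_0>0$ such that the following holds. Let $-1<t_*\leq0$ and $[-2,t_*]\subset I$, and let $-1$ be a good time. Let $\bar Z=(\bar\rho,0,\bar e)$ be a constant state which satisfies \eqref{e:bounds}, and let $W=Z-\bar Z$. If $\mu:=\int|W(x,-1)|^2P_1\dd x\leq\eps_0$, then
\[
\int|W(x,t)|^2P_1\dd x+\int_{-1}^{t_*}\!\!\int\left(\D+\frac{|v|^3}{1+|x|}\right)P_1\dd x\dd t'\leq C\mu
\]
for every good time $t\in[-1,t_*]$.
\end{lemma}

\begin{proof}
We put a bar over quantities evaluated at $\bar Z$. Then
\[
\eta:=\eta(Z|\bar Z)=-S+\bar S_\rho\,\rho+(E+\bar p)/\bar\theta.
\]
From \eqref{e:euler} and \eqref{e:entropy},
\[
\eta_t+\dv\big(\eta v+(p-\bar p)v/\bar\theta\big)+\Lambda\eta\leq-\sigma.
\]
The flux is bounded by $C(|W|^2+|v|^3)$. Let $m(t)=\int\eta P_1\dd x$, which is comparable to $\int|W|^2P_1\dd x$. Testing with $P_1$,
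\begin{equation}\label{e:m}
m'+c\int\D P_1\dd x\leq Cm+C\int\frac{|v|^3}{1+|x|}P_1\dd x.
\end{equation}

Let $b=|V_1(0,t)|\leq C\sqrt m$, and let $L\geq1$ be a large constant. At a point where $|v|>L(1+b+|x|)$, we apply Corollary \ref{c:drift} with $z=0$, $r=1$ and $\ell=|v|^{-2}$, and get
\[
|v|\leq b+C\big(\log|v|+|x|\big)+C\sqrt\D/|v|.
\]
For $L$ large, the first two terms add up to less than $|v|/2$, and so $|v|^4\leq C\D$. It follows that at every point
\begin{equation}\label{e:cubic}
\frac{|v|^3}{1+|x|}\leq\frac CL\D+L(1+b)|v|^2.
\end{equation}
We fix $L$ so that the first term is absorbed in \eqref{e:m}. This leaves
\[
m'+\frac c2\int\D P_1\dd x\leq C(m+m^{3/2}),\qquad m(-1)\leq C\mu.
\]
If $\eps_0$ is small, Gronwall's argument bounds $m$ and $\iint\D P_1$ by $C\mu$. The cubic term is then bounded by \eqref{e:cubic}.
\end{proof}

Let $\bar U$ be the conserved variables of a state $\bar Z$ as in Lemma \ref{l:energy}, and let $A_i=DF_i(\bar U)$. The Hessian of $-S$ at $\bar U$ symmetrizes these matrices. Let $G_{t,\ell}(x)$ be the matrix valued solution of
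\[
\partial_tG+A_i\partial_iG=0,\qquad G_{0,\ell}=P_\ell\,\mathrm{Id}.
\]
For $0\leq t\leq1$ and $\delta\leq\ell\leq2$, the Sobolev embedding, the local energy estimate for symmetric hyperbolic systems, and \eqref{e:P1} give
\begin{equation}\label{e:G}
|\grad^jG_{t,\ell}(x)|\leq C\norm{\grad^jP_\ell}_{H^n(B_C(x))}\leq\frac{C_{j,\delta}\,P_1(x)}{(1+|x|)^j}.
\end{equation}

\begin{lemma}[Improvement of oscillation]\label{l:improve}
There are universal constants $\lambda\in(0,1/4]$ and $\eps_1\in(0,1)$ such that the following holds. Let $-1<t_*\leq-\lambda$ and $[-2,t_*]\subset I$, and let $X$ be a mean trajectory in $[-1,t_*]$. Assume that $-1$ is a good time and that $\Os(-1)\leq\eps_1$. Then
\begin{enumerate}
\item $\Os(t)\leq C\,\Os(-1)$ for every good time $t\in[-1,t_*]$.
\item If $t_*=-\lambda$, then $\Os(t)\leq\frac12\Os(-1)$ for some good time $t\in[-2\lambda,-\lambda]$.
\end{enumerate}
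\end{lemma}

\begin{proof}
We will choose $\lambda$ first, then a number $\delta\in(0,1)$, and finally $\eps_1\leq\eps_0$. In this proof $C$ does not depend on any of them.

After a translation and a Galilean transformation, $X(-1)=0$ and the state $\bar Z=\int Z(x,-1)P_1\dd x$ has velocity zero. Lemma \ref{l:energy} applies with $\mu=\Os(-1)$. As long as $|X|\leq\lambda\leq\tau$, we have
\begin{equation}\label{e:compare}
P_\tau(x-X)\leq CP_\tau(x)\leq C\lambda^{-n}P_1(x),
\end{equation}
and hence $|X'|\leq C\lambda^{-n}\sqrt\mu$. So if $\eps_1$ is small, $|X|\leq\lambda$ in all of $[-1,t_*]$. Then $\Os(t)\leq C\lambda^{-n}\mu$, which is the first statement.

For the second statement, let $\tilde W=U-\bar U$ and $J=\mathrm{diag}(1,\bar\rho\,\mathrm{Id},1)$. Then $|\tilde W-JW|\leq C|W|^2$ and
\[
\tilde W_t+A_i\partial_i\tilde W+\Lambda\tilde W=-\partial_iN_i,\qquad N_i=F_i(U)-F_i(\bar U)-A_i\tilde W.
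\]
From the form of the fluxes in \eqref{e:euler}, $|N|\leq C(|W|^2+|v|^3)$. Using $G_{t-t',\,t-t'+\delta}$ as a test function, we obtain Duhamel's formula at good times:
\[
P_\delta*\tilde W(t)=G_{t+1,\,t+1+\delta}*\tilde W(-1)-\int_{-1}^t\partial_iG_{t-t',\,t-t'+\delta}*N_i(t')\dd t'.
\]
Write the first term on the right as $JH(x,t)$, and let $t\in[-2\lambda,-\lambda]$. Since $t+1+\delta\geq1/2$, \eqref{e:G} applies to that term with universal constants. Thus
\begin{equation}\label{e:H}
|H|+|\grad H|\leq C\int|\tilde W(x,-1)|P_1\dd x\leq C\sqrt\mu\qquad\text{in }B_1.
\end{equation}
The second term has a derivative on the kernel, which supplies the factor $(1+|x|)^{-1}$ needed for the cubic part of $N$. By \eqref{e:G} and Lemma \ref{l:energy}, this term is at most $C_\delta\mu$ in $B_1$. The same bound holds for $P_\delta*(\tilde W-JW)$. Moreover, $|W-P_\delta*W|^2\leq C\delta\D$ by \eqref{e:point}. Therefore
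\[
|W(x,t)-H(0,t)|^2\leq C\mu|x|^2+C_\delta\mu^2+C\delta\,\D(x,t)\qquad\text{for }x\in B_1.
\]
We integrate this against $P_\tau$, using that $\int_{B_1}|x|^2P_\tau\dd x\leq C\lambda$. Outside $B_1$ we have $P_\tau\leq C\lambda P_1$, and we use Lemma \ref{l:energy} and \eqref{e:H}. By \eqref{e:compare}, we get
\[
\Os(t)\leq C\int|W-H(0,t)|^2P_\tau\dd x\leq C\lambda\mu+C_\delta\mu^2+C\delta\lambda^{-n}\int\D P_1\dd x.
\]
Averaging in time and using Lemma \ref{l:energy} once more,
\[
\frac1\lambda\int_{-2\lambda}^{-\lambda}\Os(t)\dd t\leq\big(C\lambda+C\delta\lambda^{-n-1}+C_\delta\eps_1\big)\mu.
\]
We choose $\lambda$, $\delta$ and $\eps_1$, in this order, so that each of the three terms is at most $1/6$.
\end{proof}

\section{Regularity}\label{s:reg}

\begin{thm}[H\"older continuity]\label{t:holder}
Let $Z$ be an entropy solution in $\R^n\times(0,T)$. There are universal constants $\alpha,c_0>0$ such that, at every good time $t$,
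\begin{equation}\label{e:campanato}
\Os_r(z,t)\leq C(r/t)^{2\alpha}\qquad\text{for all }z\in\R^n\text{ and }r\leq c_0t.
\end{equation}
Consequently, $Z(\cdot,t)$ has a representative such that
\begin{equation}\label{e:holder}
|Z(x,t)-Z(y,t)|\leq C\,\frac{|x-y|^\alpha}{t^\alpha}\qquad\text{if }|x-y|\leq t.
\end{equation}
\end{thm}

\begin{proof}
Let $\tau_*$ be the number $\tau_\eps$ of Lemma \ref{l:small} for $\eps=\eps_1$, and let $c_0=\tau_*/(R+2)$. By scaling we assume that $t=R+2$, so that $r\leq\tau_*$. We then translate this time to $-r$. Now $[-R-1,-r]\subset I$. By Lemma \ref{l:mean}, $V_\tau(\cdot,t)$ is uniformly Lipschitz for $t\in[-1,-r]$. So there is a mean trajectory in $[-1,-r]$ with $X(-r)=z$. We must show that $\Os(-r)\leq Cr^{2\alpha}$.

Lemma \ref{l:small} gives a good time $t_0\in[-1,-\tau_*]$ with $\Os(t_0)\leq\eps_1$. Suppose we have a good time $t_i$ with $\Os(t_i)\leq2^{-i}\eps_1$. If $\lambda|t_i|\geq r$, the second part of Lemma \ref{l:improve}, rescaled by $|t_i|$, gives a good time $t_{i+1}$ with
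\[
\lambda|t_i|\leq|t_{i+1}|\leq2\lambda|t_i|,\qquad\Os(t_{i+1})\leq2^{-i-1}\eps_1.
\]
The process stops at an index $i$ for which $\lambda|t_i|<r\leq|t_i|$. The first part of Lemma \ref{l:improve} then gives $\Os(-r)\leq C2^{-i}$. Since $\lambda^{i+1}\tau_*<r$, we obtain \eqref{e:campanato} with $\alpha$ defined by $\lambda^{2\alpha}=1/2$.

The quantity $\Os_r(z,t)$ controls the mean square oscillation in $B_r(z)$. So \eqref{e:holder} follows from Campanato's characterization of H\"older spaces.
\end{proof}

Once we have continuity, higher regularity is a perturbation of the following estimate with constant coefficients. We write $\delta_hu(x,t)=u(x+h,t)-u(x,t)$.

\begin{lemma}\label{l:linear}
Let $A_i$ be as in section \ref{s:improve}, and let $1<q<\infty$. Assume that $u$, $\Psi$ and $f$ belong to $L^q(\R^n\times(-1,0))$, that $u$ vanishes near $t=-1$, and that
\[
u_t+A_i\partial_iu+\Lambda u=\dv\Psi+f.
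\]
Then $\norm{\delta_hu}_{L^q}\leq C_q\big(\norm{\delta_h\Psi}_{L^q}+|h|\norm f_{L^q}\big)$.
\end{lemma}

\begin{proof}
We have $u=\mathcal K(\dv\Psi+f)$, where $\mathcal K$ is the Duhamel operator. It is enough to show that $\grad\mathcal K$ is bounded in $L^q(\R^{n+1})$. Its symbol is $i\xi\,(i\omega+i\xi_jA_j+|\xi|)^{-1}$. Since $\xi_jA_j$ is symmetric with respect to a fixed inner product, the inverse matrix is bounded by $C/(|\omega|+|\xi|)$. Hence the derivatives $\partial_\omega^l\partial_\xi^\beta$ of the symbol are bounded by $C_{l,\beta}|\omega|^{-l}|\xi|^{-|\beta|}$, and the Marcinkiewicz multiplier theorem \cite[Chapter IV]{St} applies.
\end{proof}

We will also use Calder\'on's theorem \cite{Ca}: if $\chi$ is Lipschitz and $1<q<\infty$, the commutator $[\Lambda,\chi]$ is bounded in $L^q(\R^n)$, with norm at most $C_q\norm{\grad\chi}_{L^\infty}$. We can now prove the main result.

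\begin{thm}[Regularity for the Euler system with critical diffusion]\label{t:main}
Let $n\geq1$, and let $Z=(\rho,v,e)$ be an entropy solution of \eqref{e:euler} in $\R^n\times(0,T)$ with $M^{-1}\leq\rho,e\leq M$. After a modification on a null set, $Z$ and all its spatial derivatives are continuous, and
\[
|\grad^jZ(x,t)|\leq\frac{C_j}{t^j}\qquad\text{for all }j\geq1,\ x\in\R^n,\ t\in(0,T).
\]
The constant $C_j$ depends only on $j$, $n$, $M$ and the equation of state. If $Z$ is periodic in $x$, or if $v$ is bounded, then $Z$ is $C^\infty$ in $(x,t)$.
\end{thm}

\begin{proof}
Fix $j\geq1$ and $t_0\in(0,T)$. Let $\kappa>0$ be a small number, to be chosen depending on $j$. Pick $r\in[\kappa t_0,2\kappa t_0]$ such that $t_1=t_0-r$ is a good time, and let $b(z)=(P_r*v)(z,t_1)$. By \eqref{e:P1} and \eqref{e:campanato}, $r|\grad b|\leq C\kappa^\alpha\leq1/2$. Hence the lines $x=z+(t-t_1)b(z)$, $z\in\R^n$, cover $\R^n\times[t_1,t_0]$.

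We fix one such line. A Galilean transformation, a translation and a scaling by $r$ take it to $x=0$, and take $[t_1,t_0]$ to $[-1,0]$. Let $Q_\varrho=B_\varrho\times(-\varrho,0)$. Since $z$ and $t_0$ are arbitrary, it is enough to prove that in the new variables $\grad^jU$ is continuous and bounded by $C_j$ in $Q_{1/2}$.

Let $\bar Z=\int Z(x,-1)P_1\dd x$, which has velocity zero. By \eqref{e:campanato} and Lemma \ref{l:energy}, $\int|Z-\bar Z|^2P_1\dd x\leq C\kappa^{2\alpha}$ at good times in $[-1,0]$. Together with \eqref{e:holder}, this gives
\begin{equation}\label{e:flat}
|U-\bar U|\leq C\kappa^\alpha\quad\text{in }Q_1,\qquad\int|U-\bar U|P_1\dd x\leq C\quad\text{for a.e. }t\in(-1,0).
\end{equation}

Let $q_k=(j+1)(n+2)/k$, with $q_0=\infty$. We claim that
\begin{equation}\label{e:induction}
\norm{\grad^kU}_{L^{q_k}(Q_\varrho)}\leq C_{j,\varrho}\qquad\text{for all }\varrho<1\text{ and }0\leq k\leq j+1.
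\end{equation}
The case $k=0$ is \eqref{e:flat}. Assume the claim up to some $k\leq j$. Let $q=q_{k+1}$ and $\varrho<\varrho'<1$. Take $\zeta\in C_c^\infty(B_1)$ equal to one near $\overline B_{\varrho'}$, and a multi-index $\beta$ with $|\beta|=k$. Set
\[
w=\partial^\beta\big(\zeta(U-\bar U)\big),\qquad\Phi_i=\partial^\beta\big(F_i(U)-F_i(\bar U)\big).
\]
Then
\begin{equation}\label{e:w}
w_t+\partial_i\Phi_i+\Lambda w=f_0:=-\partial^\beta\Lambda\big((1-\zeta)(U-\bar U)\big)\qquad\text{in }Q_{\varrho'},
\end{equation}
and $f_0$ is bounded there by \eqref{e:flat}. Let $\chi(x,t)\geq0$ be a smooth function which equals one in $Q_\varrho$ and has compact support in $B_{\varrho'}\times(-\varrho',0]$. The function $u=\chi w$ solves the equation of Lemma \ref{l:linear} with
\[
\Psi_i=-\chi(\Phi_i-A_iw),\qquad f=\chi f_0+\chi_tw+\partial_i\chi\,\Phi_i+[\Lambda,\chi]w.
\]
By the inductive hypothesis and Calder\'on's theorem, $f$ is bounded in $L^q$.

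We next estimate $\delta_h\Psi$ for $h$ small. If $k=0$, \eqref{e:flat} gives $|\delta_h(\Phi_i-A_iw)|\leq C\kappa^\alpha|\delta_hw|$ on the support of $\chi$. If $k\geq1$, then $\Phi_i-A_iw$ is $(DF_i(U)-A_i)w$ plus products of derivatives of $U$ of order less than $k$, with total order $k$ and coefficients that are smooth functions of $U$. When the difference falls on $w$, we again get at most $C\kappa^\alpha|\delta_hw|$. Every other term is $|h|$ times a product of derivatives and difference quotients of order at most $k$, with total order $k+1$. By \eqref{e:induction} and H\"older's inequality, these products are bounded in $L^q$. In both cases,
\[
\norm{\delta_h\Psi}_{L^q}\leq C\kappa^\alpha\norm{\delta_hu}_{L^q}+C_{j,\varrho,\varrho'}|h|,
\]
where the first constant is universal.

We choose $\kappa$ so that $C\kappa^\alpha C_q\leq1/2$ for $q=q_1,\dots,q_{j+1}$. Lemma \ref{l:linear} then gives $\norm{\delta_hu}_{L^q}\leq C_{j,\varrho,\varrho'}|h|$, which proves \eqref{e:induction} for $k+1$.

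Finally, we use \eqref{e:w} with $|\beta|=j$. By \eqref{e:induction} and the boundedness of the Riesz transforms, both $\grad w$ and $w_t$ are bounded in $L^{n+2}(Q_{1/2})$. Morrey's inequality in $\R^{n+1}$ shows that $\grad^jU$ is continuous and bounded in $Q_{1/2}$. The same argument applies to the derivatives of lower order and to $U$ itself.

If $v$ is bounded, then $U$ and all its spatial derivatives are bounded on compact time intervals, and the equation gives all the time derivatives. A periodic $v$ is bounded on compact time intervals, by the gradient estimate and Definition \ref{d:sol}.
\end{proof}

Sending the initial time to $-\infty$, we obtain a Liouville theorem. In particular, \eqref{e:euler} has no nontrivial backward self-similar entropy solutions $Z(x/|t|)$.

\begin{cor}
An entropy solution in $\R^n\times(-\infty,T)$ which satisfies \eqref{e:bounds} is constant.
\end{cor}

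\section{Smooth initial data}\label{s:cauchy}

We recall the local theory for the periodic problem, with $\Lambda$ replaced by $\nu\Lambda^a$, where $0<a\leq1$ and $0\leq\nu\leq1$. Let $B(U)$ be the square root of the Hessian of $-S$ with respect to $U$. The commutator $[\Lambda^a,B]$ is bounded in $L^2$ by $C_a\norm B_{C^1}$. For $a<1$ this is because its kernel is integrable, and for $a=1$ it is Calder\'on's theorem. Thus
\[
\int B^2w\cdot\Lambda^aw=\norm{\Lambda^{a/2}(Bw)}_{L^2}^2-\int Bw\cdot[\Lambda^a,B]w\geq-C_a\norm B_{C^1}^2\norm w_{L^2}^2.
\]
So the energy method for symmetrizable hyperbolic systems \cite[Chapter 2]{M} applies, uniformly in $\nu$. Smooth periodic data with $\rho,e>0$ give a unique smooth solution. It continues as long as it stays in a compact set of states and its gradient is bounded.

\begin{thm}[Blow up criterion]\label{t:cauchy}
Consider \eqref{e:euler} for an ideal gas, with smooth periodic initial data such that $\rho,\theta>0$. If the maximal time of existence $T$ of the smooth solution is finite, then
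\[
\sup_{\R^n\times[0,T)}\theta=\infty\qquad\text{or}\qquad\inf_{\R^n\times[0,T)}\rho=0.
\]
\end{thm}

\begin{proof}
By Lemma \ref{l:exp}, the integral of $\rho e^{-ks}$ over a period is nonincreasing. Letting $k\to\infty$, we get $s\geq\min s(\cdot,0)$, as in \cite{T}. This means that $\rho$ is bounded by a multiple of $\theta^{c_v}$. So if $\theta$ and $1/\rho$ are bounded, then $\rho$ and $1/\theta$ are bounded too, and \eqref{e:bounds} holds in $[0,T)$. Theorem \ref{t:main} bounds $\grad Z$ in $[T/2,T)$. Conservation of mass and momentum then bounds $v$, and the solution continues past $T$.
\end{proof}

\section{Weaker diffusion and other systems. Loss of regularity.}\label{s:examples}

We first check that the order of the diffusion cannot be lowered in \eqref{e:main}.

\begin{prop}\label{p:super}
Let $0<a<1$, and replace $\Lambda$ by $\Lambda^a$ in \eqref{e:euler}, for an ideal gas. There are smooth periodic solutions which satisfy \eqref{e:bounds} with a fixed $M$, and for which $\sup t|\grad Z|$ is arbitrarily large.
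\end{prop}

\begin{proof}
Let $U^0$ be a nonconstant periodic acoustic simple wave of the inviscid system. Its range does not change in time, and by genuine nonlinearity its gradient blows up at some finite time $T_*$. Fix $T<T_*$, and let $U^\nu$ be the solution with the same data and diffusion $\nu\Lambda^a$.

As long as $U^\nu$ is close to $U^0$ in $C^1$, the energy estimates of section \ref{s:cauchy} bound it in every Sobolev space and give $\norm{U^\nu-U^0}_{L^2}=O(\nu)$. By interpolation and continuity, $U^\nu$ exists in $[0,T]$ for small $\nu$ and converges to $U^0$ in $C^1$. If $\nu=\ell^{a-1}$, the function $U^\nu(\ell x,\ell t)$ solves the system with diffusion $\Lambda^a$. This scaling preserves \eqref{e:bounds} and $\sup t|\grad Z|$. We conclude by taking $T$ close to $T_*$, and then $\ell$ large.
\end{proof}

The second example shows that, at order one, boundedness and one strictly convex entropy are not enough. So the scalar result that follows from \cite{S} has no analogue for general systems.

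\begin{thm}\label{t:example}
There is a function $G\in C_c^\infty(\R^2)$ such that the symmetric hyperbolic system
\[
u_t+(\grad G(u))_x+\Lambda u=0,\qquad x\in\R,
\]
has a bounded solution which is smooth for $t<0$ and converges to $(\frac\pi2\operatorname{sign}x,0)$, for $x\neq0$, as $t\to0$. The system has the entropy $|u|^2/2$ and is strictly hyperbolic on the closure of the range of $u$.
\end{thm}

\begin{proof}
Let $\tau=-t$ and $\phi=\arctan(x/\tau)$. This function is bounded and harmonic in the half plane $\tau>0$. Hence $\Lambda$ acts as $\partial_t$ on $\phi$, $\phi_x$ and $\phi_t$. We define
\[
u=(\phi+2\tau\phi_t,\ 2\tau\phi_x)=(\phi+\sin2\phi,\ 1+\cos2\phi)=:\Gamma(\phi).
\]
It is bounded and has the stated limit. Using $\phi_{tt}=-\phi_{xx}$, we compute
\[
u_t+\Lambda u=(-4\tau\phi_{xx},\ -2\phi_x+4\tau\phi_{xt})=-\partial_xf(\phi),
\]
where $f(\phi)=(2+2\cos2\phi,\ 2\phi-2\sin2\phi)$.

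It remains to find $G$ with $\grad G(\Gamma(\phi))=f(\phi)$ for $|\phi|\leq\pi/2$. The derivative $\Gamma'=(1+2\cos2\phi,-2\sin2\phi)$ never vanishes. The second component of $\Gamma$ determines $|\phi|$, and the first has the sign of $\phi$. So $\Gamma$ is an embedded arc, and remains so on a slightly larger interval. Let $\mathbf n$ be its unit normal. In a tubular neighborhood we set
\[
G\big(\Gamma(\phi)+y\,\mathbf n(\phi)\big)=\int_0^\phi f\cdot\Gamma'+y\,f(\phi)\cdot\mathbf n(\phi)+\frac L2y^2,
\]
and we extend $G$ using a cutoff. Then $\grad G=f$ on the arc. Moreover, $D^2G\,\Gamma'=f'$ and $\mathbf n\cdot D^2G\,\mathbf n=L$ there. If $L$ is large, $D^2G$ is not a multiple of the identity at any point of the arc, so its eigenvalues are distinct.
\end{proof}

\section*{Appendix}

\subsection*{Proof of Lemma \ref{l:exp}}

We use the renormalization method of DiPerna and Lions \cite{DL}, with a commutator estimate in the style of Constantin, E and Titi \cite{CET}.

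Let $Y=(\rho,S)$ and $\beta(Y)=\rho e^{-kS/\rho}$. In $\{\rho>0\}$ the function $\beta$ is smooth, convex and homogeneous of degree one, and $\beta_S=-ke^{-kS/\rho}<0$. Let $f^\delta$ denote the convolution of $f$ in $x$ with a standard mollifier supported in $B_\delta$. The functions $Y^\delta$ take values in a fixed compact convex subset of $\{\rho>0\}$.

We mollify the mass equation and \eqref{e:entropy}, and multiply them by $\beta_\rho(Y^\delta)$ and $\beta_S(Y^\delta)$ respectively. To justify the chain rule in time, we mollify in $t$ as well and remove that regularization first, with $\delta$ fixed. By homogeneity and convexity,
\[
D\beta(Y^\delta)\cdot\dv(Y^\delta v^\delta)=\dv(\beta(Y^\delta)v^\delta),\qquad D\beta(Y^\delta)\cdot\Lambda Y^\delta\geq\Lambda\beta(Y^\delta).
\]
So, with $K^\delta=Y^\delta v^\delta-(Yv)^\delta$, we get
\[
\partial_t\beta(Y^\delta)+\dv(\beta(Y^\delta)v^\delta)+\Lambda\beta(Y^\delta)\leq\beta_S(Y^\delta)\,\sigma^\delta+D\beta(Y^\delta)\cdot\dv K^\delta.
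\]
As $\delta\to0$, every term but the last converges in the sense of distributions to the corresponding term in the lemma. To estimate the last one, let
\[
\omega_\delta(x,t)^2=\delta^{-n}\int_{B_\delta}|Z(x+h,t)-Z(x,t)|^2\dd h.
\]
Then $|\grad Y^\delta|\leq C\omega_\delta/\delta$. Also $|K^\delta|\leq C\omega_\delta$, because $Y$ is bounded and $K^\delta(x,t)$ does not change if we subtract the constant $v(x,t)$ from $v$. After an integration by parts, the action of the last term on a test function $\varphi$ is at most
\[
C_k\iint\left(\omega_\delta|\grad\varphi|+\frac{\omega_\delta^2}\delta|\varphi|\right)\dd x\dd t.
\]
Finally,
\[
\frac{\omega_\delta^2}\delta\leq\int_{B_\delta}\frac{|Z(x+h,t)-Z(x,t)|^2}{|h|^{n+1}}\dd h,
\]
which tends to zero in $L^1_{loc}$ since $\D\in L^1_{loc}$. This proves the first inequality of the lemma. The second follows from $\sigma\geq c\D$ and $\rho\leq M$. \qed

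\end{document}
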